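\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\ad}{ad}

\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}

\title{Failure of backward uniqueness for Leray--Hopf solutions\\ of the forced Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct two Leray--Hopf solutions of the three-dimensional Navier--Stokes equations, with the same force in $L^1_tL^2_x$, which are smooth and distinct before a time $T$ and equal from $T$ on. Thus the backward uniqueness theorem of Bardos and Tartar [Arch. Rational Mech. Anal. {\bf 50} (1973), 10--25] does not extend to the energy class, and that of Escauriaza, Seregin and \v Sver\'ak [ibid. {\bf 169} (2003), 147--157] does not extend to the linearized Navier--Stokes system.
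\end{abstract}

\section{Introduction}

Whether a dissipative evolution can carry two different states to the same state in finite time is an old question. For linear parabolic operators the answer depends on the regularity of the coefficients. Lions and Malgrange \cite{LM} proved backward uniqueness for symmetric principal parts which are Lipschitz continuous in time, and the examples of Miller \cite{Mi} and Mandache \cite{Ma} show that H\"older continuity is not enough. Del Santo and Prizzi \cite{DP} identified the Osgood condition as the threshold in time. Del Santo, J\"ah and Paicu \cite{DJP} then treated coefficients which are Lipschitz continuous neither in time nor in space.

A main reason for studying irregular coefficients comes from nonlinear equations. The difference of two solutions solves a linear equation whose coefficients are only as regular as the solutions themselves. The best known case in which this regularity falls short is the Navier--Stokes system
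\begin{equation}\label{NS}
\partial_t u-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \dv u=0,\qquad (t,x)\in[0,\infty)\times\R^3 .
\end{equation}
Its global solutions, constructed by Leray \cite{Le}, lie on each finite time interval in
\[
\mathcal H:=L^\infty_tL^2_x\cap L^2_tH^1_x .
\]
We say that {\it backward uniqueness} holds in a class of solutions if any two members $u_+$, $u_-$ which have the same force and satisfy $u_+(T)=u_-(T)$ coincide on $[0,T]$. The fields $v=\frac12(u_++u_-)$ and $w=\frac12(u_+-u_-)$ satisfy
\begin{equation}\label{lin}
\partial_t w-\Delta w+v\cdot\nabla w+w\cdot\nabla v+\nabla\pi=0,\qquad \dv w=\dv v=0 ,
\end{equation}
so the question concerns a linear parabolic system with an irregular coefficient $v$.

Bardos and Tartar \cite{BT} proved backward uniqueness for strong solutions. Kukavica \cite{Ku} refined the convexity method and applied it to equations with rough coefficients and to the two-dimensional system. Lei, Yang and Yuan \cite{LYY} treated bounded mild solutions in $\R^3$.

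Escauriaza, Seregin and \v Sver\'ak \cite{ESS1} proved backward uniqueness for the heat operator with bounded lower order terms outside a ball, with no hypothesis inside the ball. Applied to the vorticity, this handles a possibly singular solution which vanishes at the final time, and it is a key step in their regularity theorem \cite{ESS2}. The singular set of a suitable weak solution is small, so one may hope to compare two such solutions in the same way.

In the negative direction, Buckmaster and Vicol \cite{BV} showed that weak solutions can come to rest in finite time, but their solutions are not Leray--Hopf solutions. Albritton, Bru\'e and Colombo \cite{ABC} proved that {\it forward} uniqueness fails for Leray--Hopf solutions with a force in $L^1_tL^2_x$. For backward uniqueness in the Leray--Hopf class we know of no earlier proof or counterexample.

We show here that backward uniqueness fails in that class, with a force of the same size as in \cite{ABC}. The two solutions are smooth for $t<T$, and they are unbounded only near one point of space-time. Their difference has its vorticity in a solid torus which shrinks to that point. Outside the torus it is a nonzero potential flow. This potential flow acts on the vorticity of $v$, and we choose $v$ so that the resulting source cancels exactly the vorticity which would otherwise diffuse out of the torus.

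We first obtain the cancellation for a radial vortex in the plane, as an exact control problem for an ordinary differential equation. We then bend the vortex into a thin ring. Here the cancellation amounts to infinitely many conditions, and we preserve it by an implicit function theorem for compactly supported vorticities.

Several ideas are borrowed. Writing the solutions as $v\pm w$ and putting $w\cdot\nabla w$ into the force goes back to Golovkin \cite{Go}. The self-similar force and the passage from a planar vortex to a ring come from \cite{ABC}, which builds on Vishik \cite{Vi}; unlike these works, we use no instability. The control argument uses the extension technique of Jurdjevic and Kupka \cite{JK}. Compactly supported corrections for an underdetermined equation are in the spirit of Corvino \cite{Co} and of Mao, Oh and Tao \cite{MOT}.

Section \ref{secresult} contains the statements and some comments on them. Section \ref{sectools} collects three auxiliary results, and Section \ref{secproof} carries out the construction.

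\section{The non-uniqueness result}\label{secresult}

\begin{defi}
Let $f\in L^1([0,\infty),L^2(\R^3))$. A {\rm Leray--Hopf solution} is a weak solution $u$ of \eqref{NS} which belongs to $\mathcal H$ on finite time intervals, is weakly continuous in $L^2(\R^3)$, and satisfies, for all $t\geq0$,
\begin{equation}\label{energy}
\tfrac12\|u(t)\|_{L^2}^2+\int_0^t\|\nabla u\|_{L^2}^2\,ds\leq\tfrac12\|u(0)\|_{L^2}^2+\int_0^t(f,u)_{L^2}\,ds .
\end{equation}
It is {\rm suitable} if $p\in L^{3/2}_{loc}$ and, in the sense of distributions,
\begin{equation}\label{local}
(\partial_t-\Delta)\tfrac12|u|^2+|\nabla u|^2+\dv\big((\tfrac12|u|^2+p)u\big)\leq f\cdot u .
\end{equation}
\end{defi}

\begin{thm}\label{main}
Let $T>0$ and $k\in\N$. There exist a force $f$ and two suitable Leray--Hopf solutions $u_+$, $u_-$ of \eqref{NS} with the following properties.
\begin{enumerate}[(i)]
\item $u_+(t)\neq u_-(t)$ for every $t\in[0,T)$, while $u_+(t)=u_-(t)=0$ and $f(t)=0$ for $t\geq T$.
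\item $u_\pm$ and $f$ are smooth on $[0,T)\times\R^3$. The force is supported in $\{|x|\leq C\sqrt{T-t}\}$ and satisfies $|f|\leq C(T-t)^{-3/2}$. In particular $f\in L^2_tH^{-1}_x$, and $f\in L^s_tL^2_x$ for $1\leq s<4/3$.
\item For $0\leq t<T$ and $2\leq q\leq\infty$,
\[
\|u_\pm(t)\|_{L^q}\leq C(T-t)^{\frac3{2q}-\frac12},\qquad \|u_+(t)-u_-(t)\|_{H^k}\leq C(T-t)^k .
\]
In particular $u_\pm\in L^\infty_tL^3_x$.
\item Equality holds in \eqref{energy} and \eqref{local}. Each of $u_\pm$ is the only Leray--Hopf solution with its initial datum and the force $f$.
\end{enumerate}
\end{thm}

Theorem \ref{main} will be deduced from the following linear result.

\begin{thm}\label{profile}
For every sufficiently large $\beta$ there exist smooth divergence-free fields $U$ and $W\not\equiv0$ on $\R^3$, with compactly supported curls, and a smooth function $\Pi$, such that
\begin{equation}\label{decay}
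|\partial^\alpha U|+|\partial^\alpha W|\leq C_\alpha(1+|\xi|)^{-3-|\alpha|},\qquad|\Pi|\leq C(1+|\xi|)^{-2},
\end{equation}
and
\begin{equation}\label{prof}
-\beta W+\tfrac12\,\xi\cdot\nabla W-\Delta W+U\cdot\nabla W+W\cdot\nabla U+\nabla\Pi=0 .
\end{equation}
Consequently, with $\xi=x/\sqrt{T-t}$,
\begin{equation}\label{vw}
v=(T-t)^{-1/2}U(\xi),\qquad w=(T-t)^\beta W(\xi),\qquad\pi=(T-t)^{\beta-1/2}\Pi(\xi)
\end{equation}
is a solution of \eqref{lin} for $t<T$ with $w\not\equiv0$ and $\|w(t)\|_{L^2}\to0$ as $t\to T$.
\end{thm}

\begin{rem}
By \eqref{decay}, $v$ and all its spatial derivatives are bounded outside any neighbourhood of the point $(T,0)$. Without the pressure and the divergence constraint, such a coefficient could not destroy backward uniqueness in $\R^3$. The solution would vanish outside a ball by \cite{ESS1}, and then everywhere by spatial unique continuation \cite{SS}. Theorem \ref{profile} shows that this argument has no analogue for \eqref{lin}.
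\end{rem}

The bound $|u_\pm|\leq C(T-t)^{-1/2}$ in Theorem \ref{main} can be improved only in the value of the constant. This follows from the classical convexity argument \cite{BT,Ku}, which we recall.

\begin{prop}\label{classical}
Let $u_\pm$ be Leray--Hopf solutions with the same force and $u_+(T)=u_-(T)$. Set $b(t)=\frac12\|u_+(t)+u_-(t)\|_{L^\infty}$. If $b\in L^2(0,T)$, or if $b(t)\leq c(T-t)^{-1/2}$ with $c^2<1/2$, then $u_+=u_-$ on $[0,T]$.
\end{prop}

\begin{proof}
Let $\Lambda=1-\Delta$ and $z=e^{-t}\Lambda^{-1/2}(u_+-u_-)$. Applying the Leray projection to \eqref{lin} we find $\|z'+\Lambda z\|\leq2b\|\Lambda^{1/2}z\|$, in $L^2$ norms. Hence $z\in C([0,T],L^2)$, and $z\in L^2_tH^2_x\cap H^1_tL^2_x$ on $[0,T']$ for each $T'<T$. Where $z\neq0$, the quotient $n=\|\Lambda^{1/2}z\|^2/\|z\|^2$ satisfies
\[
n'=\frac{2\big(z'+\Lambda z-(\Lambda-n)z,\,(\Lambda-n)z\big)}{\|z\|^2}\leq2b^2n,\qquad(\log\|z\|)'\geq-n-2b\sqrt n .
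\]
Suppose that $z(t_0)\neq0$. As long as $z\neq0$, we get $n\leq C$ in the first case and $n\leq C(T-t)^{-2c^2}$ in the second. In both cases $n+2b\sqrt n$ is bounded by a function integrable on $(t_0,T)$. Therefore $z(T)\neq0$, a contradiction.
\end{proof}

\begin{rem}
Our force is singular at $(T,0)$, and we do not settle the case $f=0$. By Proposition \ref{classical}, an unforced example with smooth data would have to contain a singular solution.
\end{rem}

\section{Bilinear control and the Biot--Savart law}\label{sectools}

\subsection{A control system on $SL_4(\C)$}

Let $E_{jk}$ be the elementary $4\times4$ matrices, and set
\begin{equation}\label{AB}
A=E_{12}+E_{23}+E_{34}+10E_{32}-9E_{41},\qquad B=-E_{21}+2E_{31}+2E_{32}-3E_{41}.
\end{equation}
A {\it control} is a real function $\eta\in L^1(0,S)$, where $S>0$ is arbitrary. Let $M_\eta$ solve $M'=(A+i\eta B)M$, $M(0)=I$. Since $A$ and $B$ have trace zero, $M_\eta(s)\in SL_4(\C)$. The map $\eta\mapsto M_\eta(S)$ is smooth, with differential
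\[
\dot\eta\mapsto M_\eta(S)\int_0^S\dot\eta(s)\,M_\eta(s)^{-1}iB\,M_\eta(s)\,ds .
\]
We call $\eta$ {\it regular} if this differential maps onto the tangent space of $SL_4(\C)$. Equivalently, the matrices $M_\eta(s)^{-1}iBM_\eta(s)$, $0\leq s\leq S$, span $\mathfrak{sl}_4(\C)$ over $\R$.

\begin{lem}\label{control}
Every $G\in SL_4(\C)$ equals $M_\eta(S)$ for some $S>0$ and some regular control $\eta$.
\end{lem}

\begin{proof}
The matrices $M_\eta(S)$ form a semigroup $\mathcal S$, by concatenation of controls. We first show that $\mathcal S$ is dense. Following \cite{JK}, let $\mathcal C$ be the set of $Z\in\mathfrak{sl}_4(\C)$ such that $e^{tZ}\in\overline{\mathcal S}$ for all $t\geq0$. By the Lie product and commutator formulas, $\mathcal C$ is a closed convex cone and $\mathcal C\cap(-\mathcal C)$ is a real Lie algebra. Moreover
\begin{equation}\label{Ad}
\pm Z\in\mathcal C\quad\Longrightarrow\quad e^ZAe^{-Z}\in\mathcal C .
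\end{equation}

Constant controls give $A+itB\in\mathcal C$ for all real $t$. Dividing by $|t|$ and letting $t\to\pm\infty$, we obtain $\pm iB\in\mathcal C$. From \eqref{AB},
\[
B^2=-2E_{31},\quad B^3=0,\quad E_{31}A=E_{32},\quad AE_{31}=E_{21},\quad E_{32}B=-E_{31},\quad BE_{21}=2E_{31}.
\]
Hence $\ad_B^4A=6B^2AB^2=0$ and $\ad_B^3A=3BAB^2-3B^2AB=-18E_{31}$. So $e^{itB}Ae^{-itB}$ is a cubic polynomial in $t$ with leading term $3it^3E_{31}$, and \eqref{Ad} gives $\pm iE_{31}\in\mathcal C$. Next,
\[
e^{itE_{31}}Ae^{-itE_{31}}=A+itJ,\qquad J:=[E_{31},A]=E_{32}-E_{21},
\]
so $\pm iJ\in\mathcal C$. Since $[iB,iJ]=E_{31}$, we conclude that $\C E_{31}\subseteq\mathcal C$.

The set $\mathfrak h=\{Z:\C Z\subseteq\mathcal C\}$ is a complex Lie algebra containing $E_{31}$. If $Z\in\mathfrak h$, $c\in\C$, $|c|=1$ and $t>0$, then by \eqref{Ad} and convexity $\mathcal C$ contains
\[
\frac1{2\pi}\int_0^{2\pi}\big(1+\real(\bar ce^{i\tau})\big)\exp(te^{i\tau}Z)\,A\exp(-te^{i\tau}Z)\,d\tau=A+\frac{ct}2[Z,A].
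\]
Letting $t\to\infty$ we see that $[Z,A]\in\mathfrak h$. Thus $\mathfrak h$ contains $J$ and $[J,A]=H+10E_{31}$, where $H={\rm diag}(1,-2,1,0)$. It therefore contains $H$ and
\[
[H,A]=3(E_{12}+10E_{32})-3E_{23}+E_{34}+9E_{41}.
\]
It also contains the components of $[H,A]$ and of $J$ in the eigenspaces of $\ad_H$. These are multiples of $E_{12}+10E_{32}$, $E_{23}$, $E_{34}$, $E_{41}$, $E_{32}$ and $E_{21}$. Since $E_{12},E_{23},E_{34},E_{41}$ generate $\mathfrak{sl}_4(\C)$, we have $\mathcal C=\mathfrak{sl}_4(\C)$. As $SL_4(\C)$ is connected, $\mathcal S$ is dense.

The real span of the conjugates of $iB$ is a nonzero ideal of $\mathfrak{sl}_4(\C)$, which is simple as a real Lie algebra. Hence finitely many matrices $G_j^{-1}iBG_j$, with $G_j\in SL_4(\C)$, span $\mathfrak{sl}_4(\C)$ over $\R$. By density and concatenation there is a control whose path $M_\eta$ passes as close as we wish to each $G_j$ in turn. Such a control is regular. By the implicit function theorem, a nonempty open set $\mathcal N\subseteq SL_4(\C)$ consists of endpoints of regular controls. By density again, $G=G'G''$ with $G'\in\mathcal S$ and $G''\in\mathcal N$. A regular control followed by any control is regular, and the lemma follows.
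\end{proof}

\subsection{The Biot--Savart law of a thin ring}

Let $D\subseteq\R^2_y$ be the open disc of radius $R$ centred at $0$. For an integer $j\geq0$ we denote by $H^j_D$ the space of real functions in $H^j(\R^2)$ supported in $\overline D$. The space $C_0^\infty(D)$ is dense in it. We write
\[
\nabla^\perp=(-\partial_2,\partial_1),\qquad\Gamma=\frac1{2\pi}\log|y|,\qquad K_0g=\nabla^\perp\Gamma*g .
\]

Let $(r,\vartheta,z)$ be cylindrical coordinates in $\R^3_\xi$. For $0<\eps<1/(6R)$ set $y=(z,r-1/\eps)$. If $g\in H^2_D$, then $g(y)e_\vartheta$ is a compactly supported divergence-free field in $\R^3$. The velocity associated with it by the Biot--Savart law has the form $u^z(y)e_z+u^r(y)e_r$, and we put $K_\eps g=(u^z,u^r)$. In the variables $y$,
\begin{equation}\label{divcurl}
\curl K_\eps g=g,\qquad\dv K_\eps g=-\frac{\eps}{1+\eps y_2}(K_\eps g)_2 .
\end{equation}

\begin{lem}\label{BS}
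For every $j\geq2$, the operators $K_\eps:H^j_D\to H^{j+1}(D)$ are bounded and converge in norm to $K_0$ as $\eps\to0$.
\end{lem}

\begin{proof}
Let $y\in3D$ and $y'\in D$. Let $\xi$ have coordinates $y$ and angle $0$, and let $\xi'$ have coordinates $y'$ and angle $\eps\tau$. The kernel $k_\eps(y,y')$ of $K_\eps$ consists of the $z$ and $r$ components of
\[
\frac{1+\eps y_2'}{4\pi}\int_{-\pi/\eps}^{\pi/\eps}\frac{e_\vartheta(\xi')\times(\xi-\xi')}{|\xi-\xi'|^3}\,d\tau .
\]
We have $|\xi-\xi'|^2=|y-y'|^2+4rr'\sin^2(\eps\tau/2)\geq|y-y'|^2+c\tau^2$. Hence $|k_\eps|\leq C|y-y'|^{-1}$. By dominated convergence, $k_\eps$ tends pointwise to the corresponding integral over a straight line, which is $\nabla^\perp\Gamma(y-y')$. A second use of dominated convergence gives
\[
\|K_\eps g-K_0g\|_{L^1(3D)}\leq o(1)\|g\|_{L^\infty}\leq o(1)\|g\|_{H^j}.
\]
Interior estimates for the elliptic system \eqref{divcurl} now give $\|K_\eps g\|_{H^{j+1}(2D)}\leq C\|g\|_{H^j}$, uniformly in $\eps$. So $K_\eps g-K_0g$ has zero curl, and its divergence has norm at most $C\eps\|g\|_{H^j}$ in $H^j(2D)$. The interior estimate for this difference concludes the proof.
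\end{proof}

\subsection{A parametrix which preserves supports}

We use Bogovski\u\i's operator \cite{Bo,CM}. There are linear operators $\mathcal B_1,\mathcal B_2$, bounded from $H^j_D$ to $H^{j+1}_D$ for all integers $j\geq0$, and a function $\varrho\in C_0^\infty(D)$, such that
\begin{equation}\label{bog}
\partial_1\mathcal B_1q+\partial_2\mathcal B_2q=q-\varrho\int q\,dy .
\end{equation}
Fix $0<R_0<R$ and let $\mathcal A=\{R_0<|y|<R\}$. Let $\mathcal O$ be the open set of fields $V\in H^4(D,\R^2)$ which have no zero in $\overline{\mathcal A}$.

\begin{lem}\label{parametrix}
There are bounded linear operators $\mathcal P_V:H^2_D\to H^4_D\times H^3_D$, depending smoothly on $V\in\mathcal O$, with the following properties. Let $j\geq2$, $q\in H^j_D$ and $(g,h)=\mathcal P_Vq$.
\begin{enumerate}[(i)]
\item If $V\in H^{j+2}(D)$, then $(g,h)\in H^{j+2}_D\times H^{j+1}_D$.
\item If $V\in H^{j+3}(D)$, then $-\Delta g+V\cdot\nabla h-q$ lies in $H^{j+1}_D$, with norm at most $C_{j,V}\|q\|_{H^j}$.
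\end{enumerate}
\end{lem}

\begin{proof}
Take $\chi_1,\chi_2\in C_0^\infty(D)$ with $\chi_1=1$ near $\{|y|\leq R_0\}$ and $\chi_2=1$ near the support of $\chi_1$. The symmetric matrix
\[
F_{lm}=\tfrac12(1-\chi_1)(\mathcal B_l\mathcal B_m+\mathcal B_m\mathcal B_l)q
\]
has entries in $H^{j+2}_D$ and is supported in $\overline{\mathcal A}$. Write $\equiv$ for equality up to a term bounded in $H^{j+1}_D$ by $C\|q\|_{H^j}$. Using \eqref{bog} twice, we get $\sum\partial_l\partial_mF_{lm}\equiv(1-\chi_1)q$.

At a point where $V\neq0$, there are a unique number $a$ and a unique vector $b$ such that
\[
F=-aI+\tfrac12(V\otimes b+b\otimes V).
\]
Indeed, this is a linear system of three equations in three unknowns. If $F=0$, evaluating the quadratic form on $V^\perp$ gives $a=0$, and then $b=0$. The pair $(a,b)$ is linear in $F$, with coefficients which are smooth functions of $V\neq0$. We extend it by zero outside $\mathcal A$ and define
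\[
g=a-\chi_2\,\Gamma*(\chi_1q),\qquad h=\dv b .
\]
Since $H^{j+2}(D)$ is an algebra on which smooth functions act smoothly, we obtain (i) and the smooth dependence on $V$.

If $V\in H^{j+3}(D)$, then $\sum\partial_l\partial_m(V_lb_m)\equiv V\cdot\nabla\dv b$, because the other terms contain at most one derivative of $b$ and two of $V$. Therefore
\[
-\Delta g+V\cdot\nabla h\equiv\sum\partial_l\partial_mF_{lm}+\chi_1q\equiv q.\qedhere
\]
\end{proof}

\section{The self-similar profile}\label{secproof}

\subsection{The equation for the vorticities}\label{reduction}

Let $\kappa>0$, and relate $\beta$ to $\eps$ by $\kappa=\eps^2(2\beta-1)$. Instead of \eqref{prof} we solve
\begin{equation}\label{profeps}
\eps^2(\xi\cdot\nabla W-2\beta W)-\Delta W+U\cdot\nabla W+W\cdot\nabla U+\nabla\Pi=0 .
\end{equation}
If $(U,W,\Pi)$ solves \eqref{profeps} and $\lambda^2\eps^2=1/2$, then $(\lambda U(\lambda\xi),W(\lambda\xi),\lambda\Pi(\lambda\xi))$ solves \eqref{prof}.

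Let $W$ and $U$ be the Biot--Savart fields of $g(y)e_\vartheta$ and $h(y)e_\vartheta$, where $g,h$ are smooth and supported in $\overline D$. These vorticities have zero integral, so $U$ and $W$ satisfy \eqref{decay}. For an axisymmetric divergence-free field $u$ without swirl, with $\curl u=\omega e_\vartheta$, one has
\begin{gather*}
\curl(u\cdot\nabla u)=\big(\partial_z(u^z\omega)+\partial_r(u^r\omega)\big)e_\vartheta,\qquad\curl(\xi\cdot\nabla u)=(\xi\cdot\nabla\omega+\omega)e_\vartheta,\\
\curl\Delta u=(\partial_z^2+\partial_r^2+r^{-1}\partial_r-r^{-2})\omega\,e_\vartheta .
\end{gather*}
Hence the curl of the left side of \eqref{profeps} is $\mathcal F_\eps(g,h)e_\vartheta$, where, in the variables $y$,
\begin{gather*}
\mathcal F_\eps(g,h)=-(\Delta+\kappa)g+\dv(gK_\eps h+hK_\eps g)+\mathcal R_\eps g,\\
\mathcal R_\eps=\eps^2y\cdot\nabla+\Big(\eps-\frac\eps{1+\eps y_2}\Big)\partial_2+\frac{\eps^2}{(1+\eps y_2)^2}.
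\end{gather*}
If $\mathcal F_\eps(g,h)=0$, the terms of \eqref{profeps} other than $\nabla\Pi$ add up to a curl-free field of size $O(|\xi|^{-3})$. Then \eqref{profeps} holds with a smooth $\Pi=O(|\xi|^{-2})$.

To prove Theorem \ref{profile} it is therefore enough to find $\kappa>0$ and $D$ such that, for every small $\eps>0$, the equation $\mathcal F_\eps(g,h)=0$ has a smooth solution supported in $\overline D$ with $g\neq0$. We begin with $\eps=0$.

\subsection{The planar solution}

Let $(\rho,\theta)$ be polar coordinates in $\R^2_y$, and define
\[
\mathcal E(\psi,\Psi)=-(\Delta+\kappa)\Delta\psi+\nabla^\perp\Psi\cdot\nabla\Delta\psi+\nabla^\perp\psi\cdot\nabla\Delta\Psi .
\]
If $\psi$ and $\Psi$ vanish at infinity and have compactly supported Laplacians, then $\mathcal E(\psi,\Psi)=\mathcal F_0(\Delta\psi,\Delta\Psi)$.

\begin{prop}\label{planar}
There exist $\kappa>0$, $R_0>1$, $c>0$, real functions $\psi_0,\psi_1\in C^\infty(\R^2)$ and real radial functions $\Psi_0,\Psi_1\in C_0^\infty(\{\rho<R_0\})$ such that
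\begin{enumerate}[(i)]
\item $\mathcal E(\psi_0,\Psi_0)=0$ in $\R^2$, and $\psi_0=c\rho^{-2}\cos2\theta$ for $\rho\geq R_0$;
\item $(\psi_1,\Psi_1)$ solves in $\R^2$ the linearization of $\mathcal E=0$ at $(\psi_0,\Psi_0)$, and $\psi_1=\rho^2\cos2\theta$ for $\rho\geq R_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $s=\log\rho$. For a real $\eta\in C_0^\infty(0,S)$ we take
\begin{equation}\label{ansatz}
\Psi=-\frac12\int_s^\infty\eta(s')\,ds',\qquad\psi=\real\big(e^s\varphi(s)e^{2i\theta}\big).
\end{equation}
Then $\nabla^\perp\Psi=\frac\eta{2\rho}e_\theta$, $\partial_\rho\Delta\Psi=\frac12\rho^{-3}(\eta''-2\eta')$ and $\Delta\psi=\rho^{-1}\real\big((\varphi''+2\varphi'-3\varphi)e^{2i\theta}\big)$. So $\mathcal E(\psi,\Psi)=0$ reduces to the Orr--Sommerfeld equation
\begin{equation}\label{OS}
\varphi''''-10\varphi''+9\varphi+(\kappa e^{2s}-i\eta)(\varphi''+2\varphi'-3\varphi)+i(\eta''-2\eta')\varphi=0 .
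\end{equation}
This can be rewritten as
\[
(\varphi''+i\eta\varphi)''-\big((10-\kappa e^{2s})\varphi'+2i\eta(\varphi'+\varphi)\big)'+(9-3\kappa e^{2s}+3i\eta)\varphi=0 .
\]
In the variables
\[
X_1=\varphi,\quad X_2=\varphi',\quad X_3=\varphi''+i\eta\varphi,\quad X_4=X_3'-(10-\kappa e^{2s})\varphi'-2i\eta(\varphi'+\varphi),
\]
it becomes, with $A$ and $B$ as in \eqref{AB},
\begin{equation}\label{system}
X'=\big(A+i\eta B+\kappa e^{2s}(3E_{41}-E_{32})\big)X .
\end{equation}
The system \eqref{system} makes sense for all $\eta\in L^1(0,S)$.

Where $\eta=0$, equation \eqref{OS} has for every $\kappa$ the solutions $e^s$ and $e^{-3(s-S)}$, which correspond to harmonic functions $\psi$. The state of the first at $s=0$ and the state of the second at $s=S$ are
\[
X^-_\kappa=(1,1,1,-9+\kappa),\qquad X^+_\kappa=(1,-3,9,3-3\kappa e^{2S}).
\]
Let $\Theta(\eta,\kappa)=X(S)-X_\kappa^+\in\C^4$, where $X$ solves \eqref{system} with $X(0)=X_\kappa^-$.

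The vectors $X_0^\pm$ are nonzero and do not depend on $S$. By Lemma \ref{control} there are $S>0$ and a regular control $\eta_*$ with $\Theta(\eta_*,0)=0$. The differential $\partial_\eta\Theta(\eta_*,0)$ maps onto $\C^4$. By density we can choose $\eta_1,\dots,\eta_8\in C_0^\infty(0,S)$ whose images form a real basis of $\C^4$. Let $\tilde\eta\in C_0^\infty(0,S)$ be close to $\eta_*$ in $L^1$, and let $\kappa>0$ be small. The implicit function theorem gives small real numbers $a_j$ such that $\eta_0=\tilde\eta+\sum a_j\eta_j$ satisfies $\Theta(\eta_0,\kappa)=0$. The images of the $\eta_j$ under $\partial_\eta\Theta(\eta_0,\kappa)$ still form a basis.

For $\eta\in C_0^\infty(0,S)$ let $\varphi_\eta$ be the solution of \eqref{OS} on $\R$ which equals $e^s$ for $s\leq0$. The function $\psi$ in \eqref{ansatz} then equals $\rho^2\cos2\theta$ for $\rho\leq1$, so it is smooth in $\R^2$. For $\eta=\eta_0$ we have $\varphi_\eta=e^{-3(s-S)}$ for $s\geq S$. This gives (i), with $R_0=e^S$ and $c=e^{3S}$.

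Finally, choose $\dot\eta$ in the real span of the $\eta_j$ so that $\partial_\eta\Theta(\eta_0,\kappa)\dot\eta$ is the state of the solution $e^s$ at $s=S$. Differentiating \eqref{ansatz} at $\eta_0$ in the direction $\dot\eta$, we obtain (ii).
\end{proof}

From now on $\kappa$ and $R_0$ are fixed, and the disc $D$ has radius $R=R_0+1$. We set
\[
g_0=\Delta\psi_0,\qquad h_0=\Delta\Psi_0,\qquad W_0=\nabla^\perp\psi_0=K_0g_0,\qquad U_0=\nabla^\perp\Psi_0=K_0h_0 .
\]
Then $\mathcal F_0(g_0,h_0)=0$ and $g_0\neq0$. For $\rho\geq R_0$ the functions $g_0$, $h_0$, $U_0$ vanish and $|W_0|=2c\rho^{-3}$. In particular $W_0\in\mathcal O$.

\subsection{The linearized operator}

The differential of $\mathcal F_0:H^4_D\times H^3_D\to H^2_D$ at $(g_0,h_0)$ is
\[
\mathcal L(g,h)=-(\Delta+\kappa)g+U_0\cdot\nabla g+K_0g\cdot\nabla h_0+W_0\cdot\nabla h+K_0h\cdot\nabla g_0 .
\]

\begin{lem}\label{dense}
The image of $C_0^\infty(D)\times C_0^\infty(D)$ under $\mathcal L$ is dense in $H^2_D$.
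\end{lem}

\begin{proof}
Let $\zeta$ be a real continuous linear functional on $H^2_D$ which annihilates this image. It suffices to prove that $\zeta=0$ as a distribution on $D$. Define
\[
H_1=-\Gamma*\big(\nabla^\perp\cdot(\zeta\nabla h_0)\big),\qquad H_2=-\Gamma*\big(\nabla^\perp\cdot(\zeta\nabla g_0)\big).
\]
These distributions are harmonic for $\rho>R_0$ and tend to zero at infinity. Testing with $(g,0)$ and $(0,h)$ we find, in $D$,
\begin{equation}\label{adjoint}
(\Delta+\kappa+U_0\cdot\nabla)\zeta=H_1,\qquad W_0\cdot\nabla\zeta=H_2 .
\end{equation}
The Laplacian of the first equation is
\[
\Delta(\Delta+\kappa+U_0\cdot\nabla)\zeta+\nabla^\perp\zeta\cdot\nabla h_0=0 .
\]
This equation is elliptic and rotation invariant. Hence $\zeta$ is smooth in $D$, and each coefficient of $\zeta=\sum\zeta_l(\rho)e^{il\theta}$ solves a fourth order linear differential equation without singular points in $(0,R)$. So we need only show that $\zeta=0$ in $\mathcal A$.

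In $\mathcal A$, the first equation in \eqref{adjoint} says that $\zeta-H_1/\kappa$ is annihilated by $\Delta+\kappa$. Thus
\[
\zeta_l=b_l\rho^{-|l|}+Z_l,\qquad b_0=0,\qquad\mathcal TZ_l=l^2Z_l,\qquad\text{where }\ \mathcal T=(\rho\partial_\rho)^2+\kappa\rho^2 .
\]
In $\mathcal A$ we also have $W_0\cdot\nabla=2c\rho^{-3}(\sin2\theta\,\partial_\rho-\rho^{-1}\cos2\theta\,\partial_\theta)$. The $j$-th Fourier coefficient of the second equation in \eqref{adjoint} therefore reads
\begin{equation}\label{modes}
\Big(\partial_\rho+\frac{j-2}\rho\Big)\zeta_{j-2}-\Big(\partial_\rho-\frac{j+2}\rho\Big)\zeta_{j+2}=d_j\rho^{3-|j|},
\end{equation}
with constants $d_j$ and $d_0=0$.

Let $Z^-=(\partial_\rho+\frac{j-2}\rho)Z_{j-2}$ and $Z^+=(\partial_\rho-\frac{j+2}\rho)Z_{j+2}$. The recurrence relations for Bessel functions give $\mathcal TZ^\pm=(j\pm3)^2Z^\pm$. By \eqref{modes}, $P=Z^--Z^+$ is a finite linear combination of powers of $\rho$, and
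\[
(\mathcal T-(j-3)^2)(\mathcal T-(j+3)^2)P=0 .
\]
Since $\kappa\neq0$, inspection of the highest power shows that $P=0$. For $j\neq0$ the two eigenvalues differ, so $Z^-=Z^+=0$. Then $Z_{j-2}$ and $Z_{j+2}$ are multiples of powers of $\rho$, and they vanish by the same inspection. Every integer is of the form $j-2$ or $j+2$ with $j\neq0$. Hence all the $Z_l$ vanish.

Now let $j>-2$. The second term on the left of \eqref{modes} contributes $2(j+2)b_{j+2}\rho^{-j-3}$. The first term is a multiple of $\rho^{j-3}$, and it is zero for $j\geq2$. If $j\neq0$, the exponent $-j-3$ differs from both $j-3$ and $3-|j|$, so $b_{j+2}=0$. For $j=0$ we get $b_2=b_{-2}$. Since $\zeta$ is real, it follows that
\[
\zeta=b\rho^{-2}\cos2\theta\quad\text{in }\mathcal A,\qquad b\in\R .
\]

To determine $b$ we use Proposition \ref{planar}(ii). Let $\chi\in C_0^\infty(D)$ equal $1$ near $\{\rho\leq R_0\}$, and take $(g,h)=(\Delta(\chi\psi_1),\Delta\Psi_1)$. Then $K_0g=\nabla^\perp(\chi\psi_1)$ and $K_0h=\nabla^\perp\Psi_1$. So $\mathcal L(g,h)$ vanishes for $\rho\leq R_0$, and in $\mathcal A$ it equals $-\Delta\phi$, where $\phi=(\Delta+\kappa)(\chi\psi_1)$. In $\mathcal A$ the function $\phi$ equals $\kappa\rho^2\cos2\theta$ near $\rho=R_0$ and vanishes near $\rho=R$. Green's formula gives
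\[
0=\langle\zeta,\mathcal L(g,h)\rangle=\int_{\rho=R_0}(\zeta\partial_\rho\phi-\phi\partial_\rho\zeta)\,d\sigma=4\pi\kappa b .
\]
Hence $b=0$.
\end{proof}

By Lemma \ref{parametrix}(ii), the operator $\mathcal L\mathcal P_{W_0}-I$ is bounded from $H^2_D$ to $H^3_D$, so it is compact on $H^2_D$. The range of $\mathcal L\mathcal P_{W_0}$ is therefore closed and of finite codimension. By Lemma \ref{dense} there are pairs $(g_l,h_l)\in C_0^\infty(D)\times C_0^\infty(D)$, $l=1,\dots,d$, such that the map
\begin{equation}\label{onto}
H^2_D\times\R^d\ni(q,a)\longmapsto\mathcal L\Big(\mathcal P_{W_0}q+\sum_{l=1}^da_l(g_l,h_l)\Big)\in H^2_D
\end{equation}
is onto.

\subsection{End of the proof: the vortex ring}

We now prove Theorem \ref{profile}. For $(q,a,V)\in H^2_D\times\R^d\times\mathcal O$ set
\begin{equation}\label{gh}
(g,h)=(g_0,h_0)+\mathcal P_Vq+\sum_{l=1}^da_l(g_l,h_l)
\end{equation}
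and
\[
\mathcal G_\eps(q,a,V)=\big(\mathcal F_\eps(g,h),\,V-K_\eps g\big)\in H^2_D\times H^4(D,\R^2).
\]
The auxiliary unknown $V$ is included in order to obtain a smooth solution.

The maps $\mathcal G_\eps$ are smooth, and $\mathcal G_0$ vanishes at $m_0=(0,0,W_0)$. By Lemma \ref{BS} and the form of $\mathcal R_\eps$, we have $\mathcal G_\eps\to\mathcal G_0$ in $C^1$ on a neighbourhood of $m_0$. Since $\mathcal P_Vq$ is linear in $q$, the derivative of $(g,h)$ with respect to $V$ vanishes at $m_0$. Hence $d\mathcal G_0(m_0)$ is triangular, with diagonal blocks \eqref{onto} and the identity. It is onto, and as the spaces are Hilbert spaces it has a bounded right inverse $\mathcal J$.

On a sufficiently small closed ball about $0$, and for all small $\eps>0$, the map $e\mapsto e-\mathcal G_\eps(m_0+\mathcal Je)$ is a contraction of the ball into itself. Its fixed point gives a zero $(q,a,V)$ of $\mathcal G_\eps$ close to $m_0$. The pair \eqref{gh} then satisfies $\mathcal F_\eps(g,h)=0$ and $V=K_\eps g$. Moreover $g\neq0$, because $g$ is close to $g_0$.

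It remains to prove smoothness. Suppose that $q\in H^j_D$ and $V\in H^{j+2}(D)$, as is the case for $j=2$. By Lemma \ref{parametrix}(i), $g\in H^{j+2}_D$ and $h\in H^{j+1}_D$. By Lemma \ref{BS}, $V=K_\eps g\in H^{j+3}(D)$ and $K_\eps h\in H^{j+2}(D)$. The equation $\mathcal F_\eps(g,h)=0$ gives
\[
-\Delta g+V\cdot\nabla h=\kappa g-\mathcal R_\eps g-\dv(gK_\eps h)-h\dv V\in H^{j+1}_D .
\]
By Lemma \ref{parametrix}(ii) and \eqref{gh}, the left side differs from $q$ by an element of $H^{j+1}_D$. Thus $q\in H^{j+1}_D$. By induction, $g$ and $h$ are smooth on $\R^2$ and supported in $\overline D$. In view of Section \ref{reduction}, this proves Theorem \ref{profile}.\qed

\subsection{End of the proof: the two solutions}

We finally prove Theorem \ref{main}. Take $U,W,\Pi$ from Theorem \ref{profile}, with $\beta\geq2k+1$. The fields
\[
G_1=\tfrac12(U+\xi\cdot\nabla U)-\Delta U+U\cdot\nabla U,\qquad G_2=W\cdot\nabla W
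\]
are $O(|\xi|^{-3})$ and are curl-free outside a ball. The exterior of a ball in $\R^3$ is simply connected. So there are smooth functions $Q_j=O(|\xi|^{-2})$ such that $F_j=G_j+\nabla Q_j$ has compact support. For $t<T$, with $\xi=x/\sqrt{T-t}$ and $v,w,\pi$ as in \eqref{vw}, define
\begin{align*}
u_\pm&=v\pm w,\\
p_\pm&=(T-t)^{-1}Q_1(\xi)+(T-t)^{2\beta}Q_2(\xi)\pm\pi,\\
f&=(T-t)^{-3/2}F_1(\xi)+(T-t)^{2\beta-1/2}F_2(\xi).
\end{align*}
Extend all of these by zero for $t\geq T$.

For $t<T$, equation \eqref{lin} gives
\[
\partial_tu_\pm-\Delta u_\pm+u_\pm\cdot\nabla u_\pm=(\partial_tv-\Delta v+v\cdot\nabla v)+w\cdot\nabla w\mp\nabla\pi=f-\nabla p_\pm .
\]
So both fields solve \eqref{NS} with the same force. Property (i) holds because $W\not\equiv0$. By scaling and \eqref{decay} we obtain (iii), together with
\begin{gather*}
\|\nabla u_\pm(t)\|_{L^2}^2\leq C(T-t)^{-1/2},\qquad\|p_\pm(t)\|_{L^{5/3}}^{5/3}\leq C(T-t)^{-1/6},\\
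\|f(t)\|_{L^2}\leq C(T-t)^{-3/4},\qquad\|f(t)\|_{L^{6/5}}\leq C(T-t)^{-1/4}.
\end{gather*}
Since $L^{6/5}\subseteq H^{-1}$, property (ii) follows. We also see that $u_\pm\in\mathcal H\subseteq L^{10/3}_{t,x}$, that $p_\pm\in L^{5/3}_{t,x}$, and that $u_\pm$ is continuous from $[0,\infty)$ to $L^2(\R^3)$.

For $t<T$ the solutions are smooth and decay at infinity, so \eqref{energy} and \eqref{local} hold there with equality. By the bounds above, the quantities $|u_\pm|^3$, $|p_\pm||u_\pm|$, $|\nabla u_\pm|^2$ and $|f||u_\pm|$ are locally integrable up to $t=T$. Multiply a test function by a cutoff in time which equals $1$ for $t\leq T-2\delta$ and $0$ for $t\geq T-\delta$. The terms containing the derivative of the cutoff tend to zero with $\delta$, because $\|u_\pm(t)\|_{L^2}\to0$ as $t\to T$. Hence \eqref{NS} and the two equalities hold across $t=T$, and $u_\pm$ are suitable Leray--Hopf solutions.

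Let $u$ be any Leray--Hopf solution with force $f$ and $u(0)=u_+(0)$. By the weak--strong uniqueness theorem \cite{Le,Se}, a Leray--Hopf solution coincides with a smooth bounded solution in $\mathcal H$ having the same datum and force. Applying this on $[0,T']$ for each $T'<T$, we get $u=u_+$ on $[0,T)$. For $t\geq T$, subtracting the energy equality of $u_+$ from \eqref{energy} gives $\|u(t)\|_{L^2}^2\leq0$. Thus $u=u_+$ for all times. The same argument applies to $u_-$, and (iv) follows.\qed

\end{document}
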